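# Infinitely many nodal solutions of the Yamabe equation without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Yamabe equation on a closed manifold of positive Yamabe type has infinitely many sign-changing solutions in three cases: for every locally conformally flat metric; for every metric on a non-simply connected manifold of dimension 3 to 9; and for an open dense set of metrics on any manifold of dimension 3 to 9. The solutions consist of a positive background and a chain of negative bubbles near a closed geodesic. The circulant analysis by which Musso and Wei proved nondegeneracy of the symmetric crown on the sphere takes the place of symmetry.

## 1. Introduction

Let $(M,g)$ be closed and connected, of dimension $n\ge3$, and of *positive type*: the operator $L=-\Delta+\frac{n-2}{4(n-1)}\mathrm{Scal}$ is positive. Put $s=n-2$ and $p=\frac{n+2}{n-2}$. The Yamabe equation
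$$Lu=f(u),\qquad f(u)=ns|u|^{p-1}u,\tag{1}$$
is the Euler–Lagrange equation of $J(u)=\int\frac12uLu-F(u)$, where $F'=f$ and $F(0)=0$. For $v>0$ write $g_v=v^{4/s}g$. The bubbles $U_\mu(x)=(\mu/(\mu^2+|x|^2))^{s/2}$ solve (1) on $\mathbb R^n$, and we denote their energy by $J_0$.

Positive solutions of (1) always exist. The existence of even one sign-changing (nodal) solution on an arbitrary manifold is described in [CPT] as "largely an open problem". The best previous results known to me are these.

* **One solution.** Ammann and Humbert [AH] found one when $n\ge11$ and $g$ is not locally conformally flat. Clapp, Pistoia and Tavares [CPT] added $n=10$ under a pointwise lower bound on the Weyl tensor. Both proofs use minimization. The infimum of [AH] need not be attained when $3\le n\le10$ [PV2].
* **Infinitely many solutions.** These are known on the round sphere [D, dPMPP], under symmetry or foliation hypotheses [CF, CFP], and for specially constructed metrics [PV1].

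**Theorem 1.** *Let $(M,g)$ be of positive type, with $3\le n\le9$ or $g$ locally conformally flat. Assume one of the following:*

*(a) $\pi_1(M)\neq0$;*

*(b) equation (1) has a positive solution $v$ with $L-f'(v)$ invertible, and $g_v$ has a simple nondegenerate closed geodesic.*

*Then for every large integer $k$, equation (1) has a nodal solution $u_k\in C^2(M)$ with $J(u_k)=kJ_0+O(1)$.*

Case (a) involves no symmetry, genericity or nondegeneracy assumption.

**Theorem 2.** *Equation (1) has nodal solutions of arbitrarily large energy:*

*(i) for every locally conformally flat metric of positive type, in every dimension $n\geq3$;*

*(ii) for every metric of positive type on a closed 3-manifold other than $S^3$;*

*(iii) for a $C^\infty$-open dense set of metrics of positive type on any closed manifold with $3\le n\le9$.*

Part (i) follows from Theorem 1(a): by Kuiper's theorem the simply connected case is conformal to the round sphere, which [D] covers. Part (ii) follows from Theorem 1(a) and Perelman's theorem. Part (iii) is proved in Section 8. Among metrics that are not locally conformally flat, we do not settle $n\ge10$, nor simply connected manifolds on which (b) fails.

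**Method.** The crown of [dPMPP] is a constant on $S^n$ minus $k$ bubbles equally spaced on a great circle. Musso and Wei [MW] proved its nondegeneracy by diagonalizing the block circulant interaction matrix of the bubbles. We show that their Fourier symbol also governs a chain along a curve in any manifold. It controls all the sizes and spacings, uniformly in $k$. The remaining energy is essentially a power of the length of the curve, and Ważewski's retraction argument gives a critical point.

The use of $k$ as the parameter, with weighted sup norms, follows [WY, dPMPP]. Circulant matrices were used to remove symmetry from a Schrödinger equation in [dPWY].

**Conventions.** Sections 2–6 treat case (a). We fix a small $\delta>0$, put $\varepsilon=\delta^5$, and let $k\to\infty$. Constants in $O$, $\lesssim$ and $\asymp$ are independent of $\delta$ and of large $k$. The symbol $o(\cdot)$ refers to $k\to\infty$, uniformly over configurations. Terms $o(1)$ may be absorbed in powers of $\delta$.

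## 2. Configurations

### Backgrounds

Let $\mathcal Y$ be the set of positive minimizers of $J$ on the Nehari manifold $\{u\ne0:J'(u)u=0\}$, and let $J_*$ be the minimum. Since $M$ is not a sphere, the theorem of Aubin and Schoen gives $Y(M,[g])<Y(S^n)$ for the Yamabe constants [LP]. Hence $\mathcal Y$ is nonempty and compact in $C^\infty$.

For $v\in\mathcal Y$, we have $\int\phi L\phi\le C\int\phi^2$ on $\ker(L-f'(v))\oplus\mathbb Rv$. So there is a finite sum $E$ of eigenspaces of $L$ onto which all these spaces project injectively. Put $E_v=\{\psi\in E:\int\psi v=0\}$. Then
$$(L-f'(v))\phi\in E_v,\quad\phi\perp E_v\quad\Longrightarrow\quad\phi=0.\tag{2}$$
Indeed, testing with $v$ gives $\int f(v)\phi=0$, so $\phi$ is tangent to the Nehari manifold, where $J''(v)\ge0$. Testing with $\phi$ gives $J''(v)(\phi,\phi)=0$, so $\phi$ lies in the kernel. Its projection to $E$ is a multiple of that of $v$, and therefore $\phi=0$.

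By (2) and the implicit function theorem,
$$\mathcal V=\{v\text{ near }\mathcal Y:\ \psi_v:=Lv-f(v)\in E_v\}$$
is a finite-dimensional manifold of smooth positive functions. On it (2) holds, and the $L^2$ pairing of $T_v\mathcal V$ with $E_v$ is nondegenerate. Since $\mathcal V$ lies in the Nehari manifold, $J>J_*$ on $\mathcal V\setminus\mathcal Y$.

Let $\mathrm{sys}$ denote the least length of a noncontractible loop, and put $\ell_*=\min_{\mathcal Y}\mathrm{sys}(g_v)$. Choose a compact neighbourhood $\mathcal V_0\subset\mathcal V$ of $\mathcal Y$ on which $\mathrm{sys}(g_v)\ge\ell_*-\delta^4$ and $|\psi_v|\le\varepsilon$.

Except when varying $v$, **we work in the metric $g_v$**. By conformal covariance this replaces $u$ by $u/v$, the space $E_v$ by $v^{-p}E_v$, and the background by $1$.

### The Musso–Wei symbol

Put
$$h=\ell_*/k,\qquad Z=\sum_{0\ne j\in\mathbb Z/k}|j|^{-s},\qquad a=h^s/Z,$$
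where $|j|\le k/2$. Thus $Z\asymp\log k$ if $n=3$, and $Z\asymp1$ otherwise.

Discrete fields live on vertices $i\in\mathbb Z/k$ or on edges $i+\frac12$. We write $\langle\cdot\rangle$ for the mean and $\|\cdot\|$ for the root mean square. Set
$$D\varphi(x)=\frac{\varphi(x+\frac12)-\varphi(x-\frac12)}h,\qquad \mathsf M\varphi(x)=\frac{\varphi(x+\frac12)+\varphi(x-\frac12)}2.$$
Then
$$|\varphi(x)-\varphi(x')|\lesssim(|x-x'|/k)^{1/2}\|D\varphi\|.\tag{3}$$
In expressions mixing vertex and edge quantities, coefficients are transferred by $\mathsf M$.

For $0<|\theta|\le\pi$, let $\sigma=2\sin\frac\theta2$, $G(\theta)=\sum_{j\ge1}j^{-n}(1-\cos j\theta)$, and
$$\mathsf C(\theta)=2\begin{pmatrix}-G''&sG'/\sigma\\ sG'/\sigma&-s(s+1)G/\sigma^2\end{pmatrix}.$$
Through the modes $e^{i\theta x}$, this acts on pairs (edge field, vertex field). It and its inverse are taken to be zero on constants. Let $\Pi^\pm$ be its positive and negative spectral projections.

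The inequality $\det\mathsf C<0$ is exactly the hypothesis $G''<\frac{n-2}{n-1}G'^2/G$ of [MW]. We include a proof for all $n$.

**Lemma 3.** *The matrices $\mathsf C^{-1}$, $\mathsf C\Pi^+$, $\sigma\mathsf C$ and the row $(1,\cos\frac\theta2)\mathsf C$ are bounded. For $|\theta|\ge2\pi/k$ we have $|\mathsf C|\lesssim Z$. If $n=3$, then $\Pi^-\mathsf C^{-1}$ and $\mathsf C^{-1}(-\cos\frac\theta2,1)^T$ tend to $0$ as $\theta\to0$.*

*Proof.* On $(0,\pi)$ we have $G'''<0$. For $n=3$ this is because $G'''=-\frac12\cot\frac\theta2$. For $n\ge4$,
$$-G'''=\sum_j\frac{\sin j\theta}{j^{n-3}}=\frac1{(n-4)!}\int_0^\infty\frac{t^{n-4}e^{-t}\sin\theta}{|1-e^{-t+i\theta}|^2}\,dt>0.$$
The function $2GG''-G'^2$ tends to $0$ at $0$ and has derivative $2GG'''$. So it is negative on $(0,\pi]$. Hence $\det\mathsf C=4s\sigma^{-2}((s+1)GG''-sG'^2)<0$.

For $s\ge2$, $\mathsf C$ extends continuously to $0$, with determinant $2s(1-s)(\sum j^{-s})^2\ne0$. For $s=1$, put $\lambda=\log(1/|\theta|)$. Integrating $G''=-\log|\sigma|$ gives
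$$\mathsf C=2\begin{pmatrix}-\lambda&\lambda+1\\ \lambda+1&-\lambda-\frac32\end{pmatrix}+O(\theta^2\lambda)\qquad(\theta\to0).$$
The eigenvalues tend to $\frac12$ and $-\infty$, and $\mathsf C^{-1}\to\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$. All the claims follow. ∎

### Admissible configurations

A configuration consists of $v\in\mathcal V$, a closed polygon with vertices $\xi_i$ and short geodesic edges, and amplitudes $a_i=\mu_i^{s/2}=ae^{\beta_i}$.

Write $d_{i+1/2}=he^{\tau_{i+1/2}}$ for the edge lengths and $\ell$ for their sum. Let $T$ be the unit tangent of the edges, and $T_i^\pm$ its outgoing and incoming values at $\xi_i$. Vector fields are differenced using parallel transport along the polygon. Put
$$\kappa_i=\frac{T_i^+-T_i^-}h,\qquad K=\sum_i\frac{|T_i^+-T_i^-|^2}{d_{i-1/2}+d_{i+1/2}},$$
$$y=(D\beta,D\tau),\qquad y^\pm=\Pi^\pm y,\qquad m=\langle\beta\rangle-s\langle\tau\rangle.$$
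The configuration is **admissible** if $v\in\mathcal V_0$, the polygon is noncontractible, and
$$\ell\le\ell_*+\delta^4,\qquad K\le\delta^2,\qquad\|y^+\|\le\varepsilon,\qquad\|y^-\|^2+m^2\le\delta\varepsilon^2.\tag{4}$$
For each $k$ these configurations form a compact set.

Fix a cutoff $\chi$ with small support, equal to $1$ near $0$. Put $\Gamma=\chi(d)d^{-s}$, where $d$ is the distance, and
$$H_i=1-\sum_{j\ne i}a_j\Gamma(\cdot,\xi_j).$$

**Lemma 4.** *Admissible configurations satisfy:*

*(i) $|\beta|+|\tau|=O(\delta^4)$, $\beta-s\tau=O(\varepsilon)$ and $\|\kappa\|=O(\delta)$;*

*(ii) $d(\xi_i,\xi_{i+j})\asymp h|j|$ for $|j|\le k/2$;*

*(iii) $X_0=(1-D^2)^{-1}\kappa$ satisfies $\|X_0\|_\infty=O(\delta^2)$;*

*(iv) $H_i(\xi_i)=1-e^{\beta-s\tau}+o(1)$, and the error is $O(1/Z)$ if $n=3$.*

*Proof.* Part (i) follows from (3) and (4).

If $\xi$ lies at a small arclength $t$ ahead of a point $x$ of the polygon, normal coordinates give
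$$\exp_x^{-1}\xi=\int_0^tT+O(t^3),\tag{5}$$
where $T$ is transported to $x$. The total turning is $O(\delta)$, so $d(x,\xi)\ge t/2$ for $t\le t_0$, with $t_0$ independent of $\delta$. In general, let $t$ be the length of the shorter arc. One of the two arcs, closed up by a minimizing segment, is noncontractible. Hence $d(x,\xi)\ge t-2\delta^4$. This proves (ii).

Let $b^2=\langle\kappa\cdot X_0\rangle=\|X_0\|^2+\|DX_0\|^2$. Moving the vertices to $\exp(tX_0)$, $0\le t\le1$, gives
$$\ell_*-\delta^4\le\ell-t\ell_*b^2+Ct^2b^2.$$
So $b=O(\delta^2)$, and (iii) follows from (3).

Finally, (3), (5) and (ii) give $a_{i+j}\Gamma(\xi_i,\xi_{i+j})=Z^{-1}|j|^{-s}e^{\beta-s\tau}(1+O((|j|/k)^{1/2}))$. Summing over $j$ proves (iv). ∎

## 3. The reduction

We use conformal normal coordinates [LP, §5]. There are functions $\Lambda_\xi=1+O(d(\cdot,\xi)^2)$, smooth in $(v,\xi)$, such that $\hat g=\Lambda_\xi^{4/s}g_v$ satisfies
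$$\det\hat g=1+O(r^{2n}),\qquad\mathrm{Scal}_{\hat g}=O(r^2)$$
in its normal coordinates $x$ at $\xi$, where $r=|x|$. In the locally conformally flat case we take $\hat g$ flat near $\xi$. Near $\xi_i$, write $\hat u=u/\Lambda_{\xi_i}$.

Put
$$U_i=\chi(r)\Lambda_{\xi_i}U_{\mu_i}(x),\qquad V=\sum_iU_i,\qquad V_i=V-U_i,\qquad W=1-V.$$
Fix $c_1>0$ so that the balls $B_i=\{r<c_1h\}$ have disjoint triples, and let $B=\bigcup B_i$. Put $\mu=a^{2/s}\lesssim h^2$. Define the weights
$$S=a\sum_j(h+d(\cdot,\xi_j))^{-s},\qquad S'=a\sum_j(h+d(\cdot,\xi_j))^{\frac12-s},$$
$$\Omega=S+\sum_i1_{B_i}\frac{\mu^2}{(\mu+r)^4},\qquad w=S'+\sum_i1_{B_i}\frac\mu{\mu+r}.$$
Lemma 4(ii) gives the following facts.

* We have $ka\lesssim S'\lesssim S\lesssim1$, with $S\asymp1$ on $3B_i$ and $\sup S'\to0$. Also $S/(ka)$ is bounded in $L^t$ for some $t>1$.
* We have $\|S\|_{L^{2n}}\to0$. If $n=3$ this norm is $O(1/Z)$, because $ZS\lesssim\log(2+1/\mathrm{dist}(\cdot,\text{polygon}))$.
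* The integral $\int_{B_i}\Omega$ is $O(\mu)$, $O(h^4\log k)$ or $O(h^n)$ for $n=3$, $n=4$ or $n\ge5$ respectively.

Consequently
$$\int_{B_i}\Omega=o(ah),\qquad\int(S^2+\Omega w)=o(ka),\qquad L^{-1}\Omega\lesssim w.\tag{6}$$
For the last bound, the Green function is $O(d^{-s})$, so $L^{-1}S\lesssim S'$. The potential of the $i$-th remaining term of $\Omega$ is $O(\mu/(\mu+r))$ on $B_i$ and $O(ah(h+d)^{-s})$ elsewhere.

Off $B_i$ we have $|LU_i|\lesssim a(h+d)^{-s}$. On $B_i$ we have $LU_i=f(U_i)+O(r^2U_i)$, with no error in the locally conformally flat case. For $n\le9$, direct calculation gives
$$r^2U_i\lesssim\Omega\ \text{ on }B_i,\qquad\int_{B_i}r^2U_i^2=\begin{cases}O(ah^2),&n\le8,\\O(ah),&n=9.\end{cases}\tag{7}$$
This is the only source of the dimension restriction. Since $W=-U_i+O(1)$ on $B_i$, we obtain
$$|LW-f(W)-\psi_v|\lesssim\Omega,\qquad f'(W)\lesssim1+\Omega.\tag{8}$$

Let $\bar U=(1+|x|^2)^{-s/2}$. The decaying solutions of $-\Delta z=f'(\bar U)z$ are spanned by $z_0=(x\cdot\nabla+\frac s2)\bar U$ and $z_\alpha=\partial_\alpha\bar U$ [R]. Put $\zeta_\alpha=\chi z_\alpha$ and
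$$\lambda_{i\alpha}(\phi)=\mu_i^{-n}\int\zeta_\alpha(x/\mu_i)\hat\phi\,dx.$$
Define $\zeta_{i\alpha}$ by $\int_M\zeta_{i\alpha}\phi=\mu_i^s\lambda_{i\alpha}(\phi)$. Then $|\zeta_{i\alpha}|\lesssim\Omega$.

**Lemma 5.** *For large $k$, the problem*
$$(L-f'(W))\phi=P+\psi+\sum c_{i\alpha}\zeta_{i\alpha},\qquad\lambda_{i\alpha}(\phi)=b_{i\alpha},\qquad\int\psi'\phi=ka\,b(\psi')\quad(\psi'\in E_v)$$
*has a unique solution $(\phi,\psi,c)$ with $\psi\in E_v$. It satisfies*
$$\sup\frac{|\phi|}w+\frac{|\psi|}{ka}+\max|c_{i\alpha}|\lesssim\sup\frac{|P|}\Omega+\max|b_{i\alpha}|+|b|.$$

*Proof.* By the Fredholm alternative it suffices to prove the estimate. Suppose the left side equals $1$ and the right side tends to $0$ along a sequence with $k\to\infty$.

Rescale by $\mu_i$ about any sequence of vertices. A subsequence converges to a solution of
$$(-\Delta-f'(\bar U))\phi_\infty=\sum c_\alpha\zeta_\alpha,\qquad\int\zeta_\alpha\phi_\infty=0,\qquad|\phi_\infty|\lesssim(1+|x|)^{-1}.$$
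Testing with the $z_\alpha$ gives $c_\alpha=0$, and then $\phi_\infty=0$. Hence $\max|c_{i\alpha}|\to0$. Since $w$ is small where $r\gg\mu$, also $\|\phi\|_\infty\to0$.

Next, $L\phi/(ka)$ is bounded in $L^1$, so a subsequence of $\phi/(ka)$ converges in $L^1$. Moreover $(f'(W)-f'(1))\phi/(ka)\to0$ in $L^1$. On $B$ this follows from (6). Off $B$, the first factor is bounded and tends to $0$ in measure, and $S/(ka)$ is uniformly integrable. By (2), $\phi/(ka)\to0$ in $L^1$ and $\psi=o(ka)$.

We now have $|L\phi|\le o(1)\Omega+C|\phi|1_{M\setminus B}$. For any $t>0$, off $B$ we have $|\phi|\le S'\le tS+C_tka$. Hence
$$|L\phi|\le(o(1)+Ct)\,\Omega+C\min(|\phi|,C_tka).$$
The last term, divided by $ka$, tends to $0$ in $L^{2n}$. Applying $L^{-1}$ gives $\sup|\phi|/w\le Ct+o(1)$. This is a contradiction for small $t$. ∎

If $|\phi|\le Cw$, then $|f'(W+\phi)-f'(W)|=o(1)(1+\Omega)$, because $\phi$ is small except where $|W|$ is large. Also $(1+\Omega)w\lesssim\Omega$. So (8), Lemma 5 and the contraction principle give $u=W+\phi$ with $|\phi|\lesssim w$, $|L\phi|\lesssim\Omega$, $c_{i\alpha}=O(1)$, and
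$$Lu-f(u)=\psi+\sum c_{i\alpha}\zeta_{i\alpha},\quad\psi\in E_v,\qquad\lambda_{i\alpha}(u+U_i)=0,\qquad u-1\perp E_v.\tag{9}$$
This function changes sign. By the implicit function theorem it depends in a $C^1$ way on the configuration, in a neighbourhood of the admissible set. Put $\Phi=J(u)$ and $c_0=s|S^{n-1}|$.

**Lemma 6.** $\displaystyle\Phi=J(v)+kJ_0+\tfrac{c_0}2ka\big((\ell/\ell_*)^s+O(\varepsilon)\big)$.

*Proof.* By (6) and (8), $|J(u)-J(W)|\lesssim\int(\varepsilon+\Omega)w=O(\varepsilon ka)$. Also
$$J(W)=J(1)-\int\psi_vV+\tfrac12\int VLV-\int\big[F(1-V)-F(1)+f(1)V\big].$$
By (6) and (7), $\int VLV=\sum_i\int_{B_i}f(U_i)(U_i+V_i)+o(ka)$. The bracket is $O(S^2)$ off $B$. On $B_i$ it equals $F(U_i)-f(U_i)(1-V_i)+O(\Omega+U_i)$.

Up to $o(a)$, the integrals over $B_i$ of $f(U_i)$, of $f(U_i)V_i$ and of $\frac12U_if(U_i)-F(U_i)$ are $c_0a_i$, $c_0a_i(1-H_i(\xi_i))$ and $J_0$. Therefore
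$$J(W)=J(1)+kJ_0+\tfrac{c_0}2\sum_ia_i(1+H_i(\xi_i))+O(\varepsilon ka).$$
By Lemma 4 and (3), $H_i(\xi_i)=O(\varepsilon)$ and $a_i=a((\ell/\ell_*)^s+O(\varepsilon))$. ∎

## 4. The gradient of the reduced energy

Define $A_i$ and $Q_i$ by $\partial_{a_i}\Phi=c_0A_i$ and $\nabla_{\xi_i}\Phi=c_0a_iQ_i$.

**Proposition 7.** *At an admissible critical point of $\Phi$, the function $u$ solves (1). At every admissible configuration,*
$$A_i=(H_i+R)(\xi_i)+\rho_i,\qquad Q_i=\nabla(H_i+R)(\xi_i)+o(1/Z),$$
*where $\|R\|_{C^{1,1/2}(M)}\lesssim\|S\|_{L^{2n}}$, $\rho_i=O(h)$ and $Z\|D\rho\|=O(\varepsilon^2)$.*

*Proof.* **Step 1: differentiating the constraints.** Fix $i$ and put $\nu=\mu_i^{-2}\sum_\alpha c_{i\alpha}\zeta_\alpha(x/\mu_i)$ and $\eta=\hat u+U_{\mu_i}$. On $B_i$ we have $|\eta|\lesssim1$, and interior estimates give $|\nabla\eta|\lesssim(\mu+r)^{-1}$.

When $(\mu_i,\xi_i)$ varies, only the $i$-th constraints in (9) move. Differentiating them gives
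$$\mu_i\partial_{\mu_i}\Phi=-\int\nu\,(x\cdot\nabla+\tfrac s2)\hat u,\qquad\nabla_{\xi_i}\Phi=-\int\nu\,\nabla\hat u+O\big(a\mu\max_\alpha|c_{i\alpha}|\big).\tag{10}$$
For the second formula, move the coordinate frame by parallel transport. The chart then moves with a velocity that is constant up to $O(r^2)$, and $\Lambda_{\xi_i}$ varies by $O(r)$.

Since $\mu_i^{s/2}\hat u(\mu_i\,\cdot)\to-\bar U$ in $C^1_{\rm loc}$ and $(\int\zeta_\alpha z_\beta)$ is invertible, all $c_{i\alpha}$ vanish at a critical point. Now vary $v$, working in the original metric, and differentiate $u-v\perp E_v$. As $\|u-v\|_{L^1}\to0$, we get $\dot\Phi=\int\psi\dot v+o(|\psi||\dot v|)$. So $\psi=0$ as well, and $u$ solves (1).

**Step 2: the outer expansion.** Off $B$,
$$u=1-\sum_ja_j\Gamma(\cdot,\xi_j)+R+R',\qquad R'=O(h),\quad\nabla R'=o(1/Z),\tag{11}$$
with $R$ as in the statement. To see this, split $L\phi$ into a part that is $O(S)$ and a part that is $O(\Omega1_B)$.

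The potential of the first part goes into $R$, by $W^{2,2n}$ estimates. By (6), the potential of the second is $o(h)$ off $B$, with gradient $o(ah)\sum_{j\ge1}(jh)^{-s-1}=o(1/Z)$. It goes into $R'$.

Replacing each $U_j$ by $a_j\chi(r)\Lambda_{\xi_j}r^{-s}$ costs $O(h^2)$ in total, with gradient $O(h)$. This also goes into $R'$. Finally, $\chi(r)\Lambda_{\xi_j}r^{-s}-\Gamma(\cdot,\xi_j)$ has $l$-th derivatives $O(d^{2-s-l})$. After cutting it off inside $B_j$, the weighted sum and its first two derivatives are $O(S)$, so it goes into $R$.

**Step 3: Pohozaev identities.** Write (9) in the metric $\hat g$, multiply by $(x\cdot\nabla+\frac s2)\hat u$ or by $\nabla\hat u$, and integrate over $B_i$. This expresses the integrals in (10) through the Euclidean fluxes
$$\mathcal P_0=\int_{\partial B_i}\Big(\tfrac r2|\nabla\hat u|^2-r\hat u_r^2-\tfrac s2\hat u\hat u_r\Big),\qquad\mathcal P_1=\int_{\partial B_i}\Big(\tfrac12|\nabla\hat u|^2\tfrac xr-\hat u_r\nabla\hat u\Big).$$
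We estimate the other terms.

The nonlinearity yields boundary terms, where $\hat u=O(1)$. These terms, the $\psi$ term, the metric corrections on $\partial B_i$ and the terms due to $\det\hat g-1$ are $O(h^{s+2})$ in the first identity and $O(h^{s+1})$ in the second.

The same bounds hold for $\int(x\cdot\nabla\hat g^{bc})\hat u_b\hat u_c$ and $\int(\nabla\hat g^{bc})\hat u_b\hat u_c$ respectively. Indeed, $\hat g^{bc}x_c=x_b$ implies $(x\cdot\nabla\hat g^{bc})x_c=0$ and $(\nabla\hat g^{bc})x_bx_c=0$. So the integrands are $O(r^2|\nabla\eta|^2)$ and $O(U_{\mu_i}|\nabla\eta|+r|\nabla\eta|^2)$. Note that $h^{s+2}=o(ah/Z)$ and $h^{s+1}=o(a/Z)$.

There remain multiples of $\int(2+x\cdot\nabla)\mathrm{Scal}_{\hat g}\,\hat u^2$ and $\int\nabla\mathrm{Scal}_{\hat g}\,\hat u^2$. These vanish in the locally conformally flat case. Otherwise we may replace $\hat u^2$ by $U_{\mu_i}^2$, within the errors above. Both integrals are then $O(\int_{B_i}r^2U_i^2)$, the second because the linear part of $\nabla\mathrm{Scal}_{\hat g}$ is odd.

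By (7) they are $o(ah/Z)$ and $o(a/Z)$, except for the first when $n=9$. That one equals $\mu_i^4\varpi(\xi_i)+o(ah)$, where $\varpi(\xi)$ is a constant multiple of $\Delta\mathrm{Scal}_{\hat g}(\xi)$ and is smooth in $\xi$. It contributes to $A_i$ a multiple of $a_i^{1/7}\varpi(\xi_i)$. This is $O(h)$, and so is the norm of its difference quotient. We include it in $\rho_i$.

**Step 4: the fluxes.** On $2B_i$ the Euclidean Laplacian of $H_i$ is $O(1)$. Pick $x_i\in\partial B_i$. By (11), on $\partial B_i$,
$$\hat u=-a_ir^{-s}+\hat H+\omega,\qquad|\omega|+h|\nabla\omega|=o(h/Z).$$
Here $\hat H$ is harmonic on $B_i$, and
$$\hat H(0)=(H_i+R)(\xi_i)+R'(x_i)+O(h^2),\qquad\nabla\hat H(0)=\nabla(H_i+R)(\xi_i)+O(h).$$
If $\omega$ is dropped, shrinking the sphere gives $\mathcal P_0=-\frac s2c_0a_i\hat H(0)$ and $\mathcal P_1=-c_0a_i\nabla\hat H(0)$.

On $\partial B_i$ we have $|\hat u-\hat H(0)|+h|\nabla\hat u|\lesssim1/Z$. So $\omega$ changes $\mathcal P_1$ by $o(a/Z)$, and changes $\mathcal P_0$ by
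$$o(ah/Z)-\tfrac s2\hat H(0)\int_{\partial B_i}\omega_r.$$
For $n\ge4$ the last term is also $o(ah/Z)$.

For $n=3$, the divergence theorem gives
$$\Big|\int_{\partial B_i}\omega_r\Big|\lesssim\int_{B_i}(\Omega|\eta|+|\nu|)+o(\mu).$$
Any limit of $\eta(\mu_i\,\cdot)$ solves the limit equation and constraints in the proof of Lemma 5. It differs by $O(1/|x|)$ from the constant $\lim H_i(\xi_i)=O(\varepsilon)$. By the uniqueness shown there, this limit and its multipliers depend linearly on that constant. Since $(1+|x|)^{-4}$ is integrable on $\mathbb R^3$, the flux is $O(\varepsilon\mu)$. Its contribution to $A_i$ is $O(\varepsilon^2\mu/a)=O(\varepsilon^2h/Z)$.

Finally, $x_i$ and $x_{i+1}$ are joined outside $B$ by a path of length $O(h)$. Hence $R'(x_{i+1})-R'(x_i)=o(h/Z)$, which completes the bound on $D\rho$. ∎

## 5. The circulant structure along a curved chain

In Sections 5–7, error terms for discrete fields are measured in $\|\cdot\|$ unless stated otherwise.

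Call a field $\mathfrak e$ **slow** if
$$\|\mathfrak e\|=o(1)\quad(n\ge4),\qquad\qquad\|\mathfrak e\|=O(1)\ \text{ and }\ \|hD\mathfrak e\|=o(1)\quad(n=3).$$
For $n=3$ the spectral mass of a slow field concentrates at $\theta=0$. So a bounded multiplier that tends to $0$ at $\theta=0$ maps slow fields to $o(1)$.

Define the averaging operators
$$\mathsf B_j\varphi(i)=\frac1j\sum_{x\in\mathbb Z+\frac12,\ |x|<j}\varphi(i+x),\qquad\mathsf T_j\varphi(i)=\sum_{|l|<j}\frac{j-|l|}{j^2}\varphi(i+l).$$
Their symbols are $2\sin(j\theta)/(j\sigma)$ and $2(1-\cos j\theta)/(j\sigma)^2$. These also describe their action on vector fields, since the covariant shift is unitary. Put $\mathsf B=\sum_{j\le k}j^{-s}\mathsf B_j$ and $\mathsf T=\sum_{j\le k}j^{-s}\mathsf T_j$. Then
$$|\mathsf B(\theta)|\lesssim\sum_{j\le\min(k,\pi/|\theta|)}j^{-s}\asymp\mathsf T(\theta)\lesssim Z.\tag{12}$$

At a vertex we use the tangent vector
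$$T_i=\frac2{1+T_i^+\cdot T_i^-}\cdot\frac{d_{i-1/2}T_i^++d_{i+1/2}T_i^-}{d_{i-1/2}+d_{i+1/2}}.$$
Pointwise, $|T_i^+-T_i^-|^2\lesssim h\delta^2$. Hence
$$|T_i-T_i^\pm|\lesssim h^{1/2},\qquad|T_i\cdot T_i^\pm-1|\lesssim h^2\delta^2|D\tau_i|.\tag{13}$$
Put $q=e^{2\beta-(s+1)\tau}$ and
$$Y=(Y_1,Y_2)=\big(ZD(A-\tfrac12A^2),\,-Ze^\beta Q\cdot T\big),$$
$$N_{i+1/2}=Z\big[DA-\tfrac12e^\tau(Q_i\cdot T_i^++Q_{i+1}\cdot T_{i+1}^-)\big].$$

**Lemma 8.**

*(a) $Ze^\beta Q=-s\mathsf T\big(q\kappa-(s+1)q\,D\tau\,T\big)-s\mathsf B(q\,D\beta\,T)+\text{slow}$.*

*(b) $Y_2=[\mathsf C(qy)]_2+\text{constant}+\text{slow}$.*

*(c) $N=[\mathsf Cy]_1+\mathsf M[\mathsf Cy]_2+O(\delta\varepsilon)$.*

*Proof.* (a) By Proposition 7, $Ze^\beta(Q_i-\nabla H_i(\xi_i))$ is slow. Fix a small $t>0$. The vertices $\xi_{i+j}$ with $|j|>tk$ contribute to $Ze^\beta\nabla H_i$ a field of size $O_t(k^{1-s})$, whose consecutive differences are $O_t(h^{1/2})$. This field is slow.

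For $1\le j\le tk$, let $b_j^\pm$ be the mean of $b=e^\tau T$ over the $j$ edges after or before $i$. Put $\Theta(\beta,b)=e^\beta b/|b|^{s+2}$. By (5), the pair $\xi_{i\pm j}$ contributes to $Z\nabla H_i$ the vector
$$-sj^{-s}\Big[\frac{\Theta(\beta_{i+j},b_j^+)-\Theta(\beta_{i-j},b_j^-)}{jh}+O(jh)\Big].$$
We have
$$\frac{\beta_{i+j}-\beta_{i-j}}{jh}=\mathsf B_jD\beta,\qquad\frac{b_j^+-b_j^-}{jh}=\mathsf T_jDb,\qquad Db=e^\tau(\kappa+D\tau\,T)+O(h^{1/2}).$$
Also $\kappa\cdot T=O(h^{1/2})$. Up to such errors, the differential of $\Theta$ sends $(D\beta,Db)$ to
$$e^{\beta-(s+1)\tau}\big(D\beta\,T+\kappa-(s+1)D\tau\,T\big).$$

By (3), $\beta$, $\tau$ and $T$ oscillate by $O((j/k)^{1/2})$ on the window $[i-j,i+j]$. So we may linearize $\Theta$, and move these coefficients inside or outside the averages, at total cost
$$C\sum_{j\le tk}j^{-s}(j/k)^{1/2}.$$
This is $O(t^{1/2})$ if $s=1$ and $o(1)$ otherwise.

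The terms $tk<j\le k$ of $\mathsf B$ and $\mathsf T$ give slow fields, since $hD\mathsf B_j$ and $hD\mathsf T_j$ have norm $O(1/j)$. For $s=1$, the remainder $\mathfrak e$ in (a) is therefore bounded, and $\limsup\|hD\mathfrak e\|\lesssim t^{1/2}$ for every $t$. This proves (a). In particular $\|Q\|=O(1)$.

(b) Take the scalar product with $T_i$ in the same computation, and move $T_i$ inside the averages. This gives
$$Y_2=s\mathsf B(qD\beta)-s(s+1)\mathsf T(qD\tau)+\text{slow}.$$
On nonconstant scalar modes, $\mathsf B_j$ and $\mathsf T_j$ are $O(k/j)$. So extending the sums to all $j$ adds a slow field. The full sums have symbols $2G'/\sigma$ and $2G/\sigma^2$.

(c) The terms $R$, $\rho$ and $o(1/Z)$ of Proposition 7 contribute $O(\varepsilon^2)$. A vertex $j\ge1$ steps beyond an end of the edge contributes through the error of the trapezoid rule for the derivative of $\Gamma$ along the edge. That contribution is $O(kj^{-s-3})$, so the range $j>k^{1/2}$ gives $o(1)$.

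For $j\le k^{1/2}$, we replace distance by arclength in this derivative. By (5), the relative error is $O(\alpha_j^2+(j/k)^2)$, where $\alpha_j=h\sum|\kappa|$ over the window. We have $\|\alpha_j\|_\infty\lesssim(j/k)^{1/2}$ and $\|\alpha_j\|\lesssim j/k$. So the total cost is at most $C\sum_{j\le\sqrt k}kj^{-s-1}(j/k)^{3/2}=o(1)$.

What remains is the expression for a straight chain:
$$-\frac1h\sum_{0\le j\le\sqrt k}\big[e^{\beta_{i+1+j}}\Psi(t_j^+,e^\tau)-e^{\beta_{i-j}}\Psi(t_j^-,e^\tau)\big].$$
Here $t_j^\pm$ is the sum of $e^\tau$ over the next or previous $j$ edges, and
$$\Psi(t,d)=t^{-s}-(t+d)^{-s}-\tfrac{sd}2\big(t^{-s-1}+(t+d)^{-s-1}\big),$$
with the two singular terms omitted when $j=0$.

We have $\partial_t^l\Psi=O(t^{-s-3-l})$, and likewise after differentiating in $d$. By the mean value theorem and Lemma 4(i), the sum equals its linearization at $\beta=\tau=0$, up to $O(\delta\|y\|)$. The $j$-th term of the linearization is a convolution acting on $y$, of norm $O((1+j)^{-s-2})$. So the sum may be extended to all $j$.

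It remains to compute its symbol at $\theta\ne0$. The potential $ZH_i(\xi_i)$ linearizes to $-2G''\beta+2s(G'/\sigma)\tau$, whose difference quotient is $[\mathsf Cy]_1$. The force terms give $\mathsf M[\mathsf Cy]_2$, as in (b). ∎

The next lemma says that the gradient of $\Phi$ determines $y$.

**Lemma 9.** *We have $\|DA\|=O(\varepsilon)$, and*
$$\Pi^+\mathsf C^{-1}Y=y^++O(\delta^{1/2}\varepsilon),\qquad\Pi^-\mathsf C^{-1}Y=y^-+O(\delta\varepsilon).$$

*Proof.* Since $Zh^{1/2}\to0$ and $\|Q\|=O(1)$, the definitions give
$$Ze^{\beta-\tau}DA=e^{\beta-\tau}N-\mathsf MY_2+o(1).\tag{14}$$
The field $DA$ has mean zero and $e^{\beta-\tau}=1+O(\delta)$ pointwise. Subtracting means in (14) and using Lemma 8,
$$\|DA\|\lesssim Z^{-1}(\varepsilon+\|\mathsf C(qy)\|)+o(1)=O(\varepsilon).$$
If $n=3$, then $Z\to\infty$ and $\mathsf C\Pi^+$ is bounded. So in that case $\|DA\|\lesssim\|y^-\|+\delta\varepsilon=O(\delta^{1/2}\varepsilon)$.

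Put $\mathfrak z=Z(1-\mathsf MA-e^{\beta-\tau})DA$. Since $Y_1=Z(1-\mathsf MA)DA$, (14) becomes
$$Y_1+\mathsf MY_2=e^{\beta-\tau}N+\mathfrak z+o(1).$$

If $n\ge4$, then $\mathfrak z=O(\delta\varepsilon)$. If $n=3$, the coefficient of $DA$ in $\mathfrak z$ is pointwise bounded, by Lemma 4(iv) and Proposition 7. Hence $\mathfrak z=O(\delta^{1/2}\varepsilon)$. This coefficient has consecutive differences $O(Zh^{1/2})$. Also $\|hD(DA)\|=o(1)$, by (14) and the boundedness of $\sigma\mathsf C$. So $\mathfrak z$ is slow when $n=3$.

The row $(1,\cos\frac\theta2)\mathsf C$ is bounded, so $y$ may be replaced by $qy$ in Lemma 8(c). Modulo constants, we obtain
$$Y=\mathsf C(qy)+(-\mathsf M\mathfrak e,\mathfrak e)+(\mathfrak z,0)+O(\delta\varepsilon)$$
with $\mathfrak e$ slow. Apply $\mathsf C^{-1}$ and Lemma 3. The second term becomes $o(1)$. For $n=3$ the third becomes $O(\delta^{1/2}\varepsilon)$, and its $\Pi^-$ component is $o(1)$. ∎

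## 6. Proof of Theorem 1(a)

**Lemma 10.** *At each admissible configuration there is a variation with $\dot v=0$ and $\dot\Phi\le0$ such that:*

* *$K$ has negative derivative if $K=\delta^2$;*
* *$\|y^+\|^2$ has negative derivative if $\|y^+\|=\varepsilon$;*
* *$\|y^-\|^2+m^2$ has positive derivative if it equals $\delta\varepsilon^2$.*

*Proof.* For a variation $(\dot\beta,\dot\xi=X)$,
$$\dot\Phi=c_0ka\,\langle e^\beta(A\dot\beta+Q\cdot X)\rangle,\qquad\dot\tau=e^{-\tau}DX\cdot T.$$
Let $\perp$ denote the component normal to an edge. By the Jacobi equation, the unit tangent of the edge has covariant derivative $e^{-\tau}(DX)^\perp+O(h)(|X_i^\perp|+|X_{i+1}^\perp|)$ at either end. With $\tilde\kappa_i=2h\kappa_i/(d_{i-1/2}+d_{i+1/2})$,
$$\dot K=\sum_i\tilde\kappa_i\cdot(\dot T_i^+-\dot T_i^-)+O(\|\dot\tau\|_\infty K).\tag{15}$$
Write $\|X\|_2=\|X\|+\|D^2X\|$. If $\dot\beta=0$, these formulas give
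$$\|\dot y\|+|\dot m|\lesssim\|X\|_2,\qquad\dot K=h\sum_i\kappa_i\cdot D^2X_i+O(\delta^2\|X\|_2+\delta\|X\|_\infty).\tag{16}$$

**First variation: sizes and spacings.** Let $(\vartheta_1,\vartheta_2)=(-D^2)^{-1}|\mathsf C|^{-1}Y$, with mean zero. By Lemma 9, $\|\vartheta\|_2=O(\varepsilon)$. Take
$$\dot\beta=e^{-\beta}\big((1-\tfrac12A)D\vartheta_1-\langle A\rangle\big),\qquad X_i=\vartheta_{2,i}T_i.$$
Summation by parts gives
$$\dot\Phi=-c_0ka\big(Z^{-1}\langle Y\cdot\vartheta\rangle+\langle A\rangle^2\big)\le0.$$
By (13) and Lemmas 4 and 9, $\dot y=D^2\vartheta+O(\delta\varepsilon)$ and $\dot m=-\langle A\rangle+O(\delta\varepsilon)$. Also $\langle A\rangle=-m+O(\varepsilon^2)$. Hence
$$\dot y^+=-y^++O(\delta^{1/2}\varepsilon),\qquad(\dot y^-,\dot m)=(y^-,m)+O(\delta\varepsilon).\tag{17}$$

To estimate $\dot K$, put $\varphi_i=2\vartheta_{2,i}/(1+T_i^+\cdot T_i^-)$. Then $\|D\varphi\|_\infty=O(\varepsilon)$. By the choice of $T_i$, on the edge from $i$ to $i+1$,
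$$e^{-\tau}(DX)^\perp=\tfrac12(\varphi_i\tilde\kappa_i^\perp+\varphi_{i+1}\tilde\kappa_{i+1}^\perp).$$
Up to errors of total size $o(1)$, this edge contributes to the sum in (15) the amount
$$\tfrac12\big(\varphi_i|\tilde\kappa_i^\perp|^2-\varphi_{i+1}|\tilde\kappa_{i+1}^\perp|^2\big)+\tfrac12(\varphi_{i+1}-\varphi_i)\,\tilde\kappa_i^\perp\cdot\tilde\kappa_{i+1}^\perp.$$
The number $|\tilde\kappa_i^\perp|$ is the same for the two edges at $i$, so the first part telescopes to zero. Thus $\dot K=O(\varepsilon\delta^2)$.

**Second variation: straightening.** Take $\dot\beta=0$ and $X=-(1-D^2)^{-1}\mathsf T^{-1}(Ze^\beta Q)$. The two operators are positive and commute, so $\dot\Phi\le0$.

By Lemma 8(a) and (12), $\mathsf T^{-1}(Ze^\beta Q)=-s\kappa+O(\delta^2)$. Lemma 4(iii) then gives $\|X\|_\infty=O(\delta^2)$ and $D^2X=-s\kappa+O(\delta^2)$. By (16),
$$\dot K=-2sK+O(\delta^3),\qquad\|\dot y\|+|\dot m|=O(\delta).$$

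Now add $\delta^{-1/4}\varepsilon$ times the second variation to the first. If $K=\delta^2$, then $\dot K\le\varepsilon\delta^2(C-s\delta^{-1/4})<0$. The additional error in (17) is $O(\delta^{3/4}\varepsilon)$, which is small compared with $\delta^{1/2}\varepsilon$. All three sign conditions follow. ∎

Choose $v_*\in\mathcal Y$ and a noncontractible closed $g_{v_*}$-geodesic of length $\ell_*$. Consider the configurations with background $v_*$ that are inscribed in this geodesic, have a fixed first vertex, and satisfy $y^+=0$. They have $K=0$ and $\ell=\ell_*$. The admissible ones form a closed ball $\mathcal D$ with coordinates $(y^-,m)$.

Let $\mathcal A$ be the compact set of admissible configurations with $\Phi\le\max_{\mathcal D}\Phi$. By Lemma 6, $\mathcal A$ contains no configuration with $\ell=\ell_*+\delta^4$, because $\varepsilon\ll\delta^4$. It contains none with $v\in\partial\mathcal V_0$, because $J-J_*$ has a positive lower bound there and $ka\to0$.

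Suppose $\Phi$ has no critical point in $\mathcal A$. At each point, add a small multiple of $-\nabla\Phi$ to the vector of Lemma 10. A partition of unity then gives a smooth vector field near $\mathcal A$ that has the three sign properties and satisfies $\dot\Phi\le-c<0$.

Every orbit leaves $\mathcal A$ in finite time. It can leave only through the face $\|y^-\|^2+m^2=\delta\varepsilon^2$, which it crosses transversally. So the exit point depends continuously on the initial point. Taking its coordinates $(y^-,m)$ retracts $\mathcal D$ onto $\partial\mathcal D$, which is impossible.

Hence $\Phi$ has an admissible critical point. Proposition 7 gives a nodal solution of (1), which is $C^2$ by elliptic regularity. Lemma 6 gives its energy. ∎

## 7. Proof of Theorem 1(b)

Take $\mathcal V=\mathcal V_0=\{v\}$ and $E_v=0$, so that (2) holds. Let $\gamma$ be the geodesic and $\ell_*$ its length. Let $\Xi_1,\dots,\Xi_\iota$ be $L^2$-orthonormal normal eigenfields spanning the negative space of its index form $I$, with eigenvalues $-\lambda_b<0$.

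In Fermi coordinates $(t,x^\perp)$, associate to a curve the vector $z$ with entries $z_b=\oint x^\perp\cdot\Xi_b(t)\,dt$. In the definition of admissibility, replace "noncontractible" by the conditions that the polygon winds once around the closed $\delta$-tube about $\gamma$ and that $|z|\le\delta^2$.

The total turning is $O(\delta)$. So the polygon is the graph of a normal field $\mathsf x$ with $\|\mathsf x\|_{W^{1,\infty}}=O(\delta)$. For such graphs, nondegeneracy gives
$$\ell\ge\ell_*+c\|\mathsf x\|_{H^1}^2-C|z|^2.\tag{18}$$
Hence $\|\mathsf x\|_{H^1}=O(\delta^2)$, the polygon avoids the boundary of the tube, and $\ell=\ell_*+O(\delta^4)$.

Lemma 4 still holds. Part (ii) holds because $\gamma$ is simple. In part (iii), (18) bounds the deformed length below by $\ell_*-C(\delta^2+tb)^2$, which again gives $b=O(\delta^2)$. So Sections 3–5 and Lemma 10 apply unchanged.

It remains to treat the new face $|z|=\delta^2$. There put $\Xi=\sum z_b\Xi_b/|z|$, extended to be constant on the normal fibres. Move the vertices by $\Xi$, with $\dot\beta=0$. Then $\dot z=z/|z|+o(1)$, and
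$$-\ell_*\langle\kappa\cdot\Xi\rangle=\dot\ell=I(\mathsf x,\Xi)+O(\delta^4)=-\sum\lambda_bz_b^2/|z|+O(\delta^4)\le-c\delta^2.$$
Since $Z^{-1}\mathsf T\Xi=\frac12\Xi+o(1)$, Lemma 8(a) gives
$$\dot\Phi=c_0ka\big(-\tfrac s2\langle\kappa\cdot\Xi\rangle+O(\varepsilon)\big)<0.$$

Add $\delta\varepsilon$ times this variation to that of Lemma 10. By (16), the three sign conditions persist. The variation of Lemma 10 changes $z$ by only $O(\delta^{7/4}\varepsilon)$, because its first part is tangential up to $o(1)$. So $|z|$ now strictly increases on the new face.

To define $\mathcal D$, let $(y^-,m,z)$ range over the product of the balls of radii $2\delta^{1/2}\varepsilon$ and $2\delta^2$. Inscribe a polygon in the graph of $\sum z_b\Xi_b$, with the amplitudes and the ratios of arc lengths prescribed by $m$ and $y=y^-$. The actual values of $(y,m,z)$ differ from the prescribed ones by $o(1)$. Also $\ell\le\ell_*$ and $K=O(\delta^4)$.

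Define $\mathcal A$ using the maximum of $\Phi$ over the admissible part of $\mathcal D$. If $\mathcal A$ contained no critical point, we could send the admissible points of $\mathcal D$ to their exit points and leave the others fixed. Reading off $(y^-,m,z)$ would give a continuous map without zeros on the product ball, within $o(1)$ of the identity on its boundary. This contradicts Brouwer's theorem. ∎

## 8. Proof of Theorem 2(iii)

Condition (b) is open, by the implicit function theorem. We prove that it is dense, adapting the transversality proof of the bumpy metric theorem [W] to metrics of constant scalar curvature. Perturbations are taken in a separable Banach space of smooth symmetric tensors that embeds continuously and densely in $C^\infty$.

Let $\mathcal R$ be the linearization of scalar curvature, with adjoint $\mathcal R^*\varphi=\nabla^2\varphi-(\Delta\varphi)g-\varphi\,\mathrm{Ric}$. The equation $\mathcal R^*\varphi=0$ is equivalent to
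$$\nabla^2\varphi=\varphi\Big(\mathrm{Ric}-\frac{\mathrm{Scal}}{n-1}g\Big).\tag{19}$$
A metric is *static* if (19) has a nonzero solution. Such a solution cannot vanish on an open set, by the ODE along geodesics.

**Step 1: avoiding static metrics.** Consider a static metric of given constant scalar curvature, in harmonic coordinates near a point where $\varphi\ne0$. Equation (19) and its trace can be solved for $\partial_n^2g$ and $\partial_n^2\varphi$. So the $j$-jet of the metric is a rational function of $O(j^{n-1})$ Cauchy data.

Allowing conformal factors and coordinate changes, we obtain a semialgebraic set of $j$-jets of dimension at most $(n+1)j^n/n!+O(j^{n-1})$. The space of all $j$-jets of metrics has dimension asymptotic to $\frac{n(n+1)}2j^n/n!$. For large $j$, the closure of our set is therefore nowhere dense.

Perturb $g$ so that its $j$-jet at one point lies outside this closure. The same then holds for nearby metrics at nearby points. So no nearby metric is conformal to a static metric with that scalar curvature.

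**Step 2: a nondegenerate positive solution.** At a zero of $(g,v)\mapsto L_gv-f(v)$ with $v>0$, a nonzero cokernel element would make $g_v$ static. By Step 1 the derivative is onto. By the Sard–Smale theorem, after a further small perturbation all positive solutions are nondegenerate. At least one exists.

This solution continues to all nearby $g$ and defines a smooth map $g\mapsto\bar g=g_v$. The derivative of this map has dense image in $\ker\mathcal R_{\bar g}$.

**Step 3: there are enough perturbations.** Let $\gamma$ be a prime closed geodesic of $\bar g$. Let $X\not\equiv0$ be a continuous, piecewise smooth normal field along it. We claim that the mixed derivative of length,
$$\Theta_X(\varsigma)=\int_\gamma\tfrac12(\nabla_X\varsigma)(T,T)+\varsigma(\nabla_TX,T),$$
does not vanish for all $\varsigma\in\ker\mathcal R$.

Suppose it does. By nondegeneracy, $\phi\mapsto\mathcal R(\phi\bar g)$ is invertible. Hence $\Theta_X=\mathcal R^*\varphi$ for a distribution $\varphi$. Work in a small ball that meets $\gamma$ in a single arc, on which $X$ is smooth and nonzero.

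Off the arc, $\varphi$ is smooth and solves (19). The arc has codimension at least $2$, so integrating (19) along paths bounds $\varphi$ and its first two derivatives. Thus $\varphi$ agrees off the arc with a $W^{2,\infty}$ solution $\varphi_0$ on the ball.

The difference $\varphi-\varphi_0$ is supported on the arc. If it were nonzero, then $\operatorname{tr}\mathcal R^*(\varphi-\varphi_0)$ would have transverse order at least $2$, because its leading part is a multiple of the Laplacian. But $\Theta_X$ has transverse order at most $1$. So $\varphi=\varphi_0$ and $\Theta_X=0$ in the ball. This is false, as one sees from a tensor $\varsigma$ that vanishes on $\gamma$ with $(\nabla_X\varsigma)(T,T)$ a nonnegative bump function.

**Step 4: transversality.** Write the equation for a prime closed $\bar g$-geodesic in local normal graphs, with $g$ as a parameter. Countably many such charts suffice. A cokernel element is a Jacobi field $X$ with $\Theta_X=0$ on $\ker\mathcal R$, so it vanishes by Step 3. By Sard–Smale, for generic $g$ all prime closed $\bar g$-geodesics are nondegenerate.

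Next add the unknowns $t_1\ne t_2$ and the equation $\gamma(t_1)=\gamma(t_2)$. A cokernel element now consists of a vector $\lambda$ normal to both branches and a broken Jacobi field $X$. The derivative of $X$ jumps by $\pm\lambda$ at $t_1,t_2$, and $\Theta_X=0$ on $\ker\mathcal R$. Step 3 gives $X=0$, and hence $\lambda=0$. For fixed $g$ this problem has index $2-n<0$, so for generic $g$ it has no solution.

Thus for generic $g$, every prime closed $\bar g$-geodesic is simple and nondegenerate. One exists by the Lyusternik–Fet theorem. So (b) is dense, and Theorem 1(b) completes the proof. ∎
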